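\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\setenumerate{label=(\roman*)}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\St}{St}

\title{Partial norm maps and the commutativity of finite ring spectra}
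\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an $E_N$-ring spectrum whose mod $p$ homology is non-zero and bounded above cannot kill a stable homotopy class of Adams filtration $f$ once $N\geq p^{(f+2)^2}$. This applies to all non-zero finite $p$-local rings. In particular, the cofiber of a non-zero, non-invertible element of the $p$-local stable stems is an $E_N$-ring for only finitely many $N$. We further show that the Adams filtration is determined, up to an explicit reindexing, by commutativity. The main step is that the norm maps of the little disks operads detect Adams filtration, uniformly over all finite spectra.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper addresses the question of how commutative a quotient of the sphere spectrum $\Sph$ can be. Mahowald conjectured that the cofiber $\Sph/\alpha$ of a non-zero, non-invertible class $\alpha\in\pi_*\Sph$ is never an $E_1$-ring (see \cite[\S1]{Bur22}). Burklund \cite{Bur22} disproved this in a strong form: $\Sph/p^{N+1}$ is an $E_N$-ring for odd $p$, and for every $N$ there are generalized Moore spectra of every type which are $E_N$-rings. The classes killed in these examples are powers whose exponents grow with $N$, and so lie deep in the Adams filtration. We show that high filtration is necessary, for every class and every finite ring.

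Our tool is the family of \emph{norm maps} carried by the little disks. In the homotopy theory of $G$-operads of Blumberg--Hill \cite{BH15} and Bonventre--Pereira \cite{BP19}, the spaces of norm maps of a $G$-operad $\mathcal O$ are the fixed points $\mathcal O(m)^\Gamma$, for $\Gamma$ the graph of a homomorphism from a subgroup of $G$ to $\Sigma_m$. Take $G=C_p$, let $\lambda$ be a faithful irreducible real representation, and let $\Gamma$ be the graph of the inclusion $C_p\to\Sigma_p$. For the operad of little disks in $n\lambda$ one has
\begin{equation}\label{NORM EQ}
E_{n\lambda}(p)^{\Gamma}\simeq S(n\lambda).
\end{equation}
This subspace of $E_{n\lambda}(p)$ is preserved by cyclic permutations, and remains available after the action on $n\lambda$ is forgotten. Hence any $E_N$-ring $R$ with $N\geq\dim n\lambda$ has a \emph{partial norm map}
\begin{equation}\label{PARTIAL EQ}
\mu\colon D_nR=\left(S(n\lambda)_+\otimes R^{\otimes p}\right)_{hC_p}\longrightarrow R .
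\end{equation}

From now on all spectra are localized at a prime $p$, and (co)homology has coefficients in $\F=\F_p$. We say that a ring $R$ \emph{kills} a map $\alpha\colon X\to\Sph$ if the composite of $\alpha$ with the unit is null, and we write
\[
N(f)=p^{(f+2)^2}.
\]
An $E_N$-ring is \emph{locally bounded} if each homology class generates, under the Dyer--Lashof operations, a subspace which is bounded above (Definition \ref{LB DEF}). This holds whenever $H_*R$ is itself bounded above, and so for all finite $R$, connective or not. The following is our main result.

\begin{mainthm}\label{MAIN THM}
Let $f\geq0$ and $N\geq N(f)$, and let $R$ be a locally bounded $E_N$-ring with $H_*R\neq0$. If $X$ is finite and $R$ kills $\alpha\colon X\to\Sph$, then $\alpha$ has Adams filtration greater than $f$.
\end{mainthm}

Note that the bound involves neither $X$ nor $R$. As a consequence, Mahowald's conjecture becomes true once enough commutativity is required.

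\begin{maincor}\label{MAH COR}
\leavevmode
\begin{enumerate}
\item Let $\alpha\in\pi_*\Sph$ be non-zero and non-invertible, of Adams filtration $f$. Then $\Sph/\alpha$ admits no $E_{N(f)}$-ring structure.
\item If a non-zero finite spectrum $R$ admits an $E_N$-ring structure for every finite $N$, then $\Sph^\wedge_p$ is a summand of $R^\wedge_p$.
\end{enumerate}
\end{maincor}

Theorem \ref{MAIN THM} also has a converse. For $X$ finite, write $F^s\subseteq[X,\Sph]$ for the maps of Adams filtration at least $s$. For $N\geq3$, write $C^N\subseteq[X,\Sph]$ for the maps killed by some locally bounded $E_N$-ring with non-zero homology.

\begin{mainthm}\label{FILT THM}
For all finite $X$, all $N\geq3$ and all $f\geq0$, one has $F^N\subseteq C^N$ and $C^{N(f)}\subseteq F^{f+1}$.
\end{mainthm}

The earlier obstructions known to us are of two kinds. At finite $N$ they concern particular classes. Primary operations rule out many low degree structures \cite[\S5.7]{Law20}, the Hopkins--Mahowald theorem describes the $E_2$-rings with $p=0$, and Hahn \cite{Hah17} studied $p^k$-torsion in $E_N$-rings; see \cite{Wil26} for the status of $\Sph/4$. At $N=\infty$, the May nilpotence theorem of Mathew--Naumann--Noel \cite{MNN15} excludes finite torsion rings. Moreover, by the Segal conjecture, the $p$-completion of a finite $E_\infty$-ring has a Frobenius endomorphism \cite[\S IV.1]{NS18}, and the case of Theorem \ref{MAIN THM} for finite $E_\infty$-rings may well be known to experts by way of it. We know of no earlier result at finite $N$ which applies to an arbitrary class.

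Our argument is a substitute, at finite $N$, for iterating the Frobenius. For $\alpha\colon X\to\Sph$, write $P_n(\alpha)$ for the composite $D_nX\to D_n\Sph\to\Sph$, and set
\[
n(f)=(4pf+4)\,p^{(f+1)(f+2)/2}-1 .
\]

\begin{mainthm}\label{POWER THM}
Let $X$ be finite and $n\geq n(f)$. If $\alpha\colon X\to\Sph$ has Adams filtration at most $f$, then so does $P_n(\alpha)$.
\end{mainthm}

For a fixed $\alpha$, the existence of some such $n$ follows from the calculations behind the Segal conjecture for $C_p$ \cite{LDMA80,AGM85,LR12}. For $X$ a sphere, the least $n$ with $P_n(\alpha)\neq0$ is governed by Mahowald's root invariant \cite{Jon85,BG95}, and at $p=2$ the Bredon--L\"offler conjecture would bound it in terms of the stem. Neither statement would suffice here. We need to apply $P_n$ arbitrarily often with the same $n$, and the source grows each time.

The proof of Theorem \ref{MAIN THM} has three steps.

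First, the maps killed by $R$ are closed under $P_n$. The Adem relations and local boundedness force the iterates of $P_n$ to eventually raise Adams filtration (Lemma \ref{NILP LEM}). This reduces Theorem \ref{MAIN THM} to Theorem \ref{POWER THM}.

Second, an induction along the Adams tower reduces Theorem \ref{POWER THM} to a vanishing statement for the Singer construction which is uniform in the module (Lemma \ref{KEY LEM}).

Third, for injective modules we identify the complex in question with a filtered complex computing the cohomology of the formal multiplicative group, with coefficients in a character $c\in\Z_p$. Its differentials can be arbitrarily long. However, the $p$-adic digits of $c$ constrain where a long differential can start, and this gives a bound independent of $c$.

\begin{remark}
Two questions are left open. We do not claim that $N(f)$ is sharp; Theorem \ref{FILT THM} shows only that the optimal bound is at least linear in $f$. Also, the rings which exhibit $F^N\subseteq C^N$ are not finite, and we do not know whether every class of high filtration is killed by a non-zero finite $E_N$-ring.
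\end{remark}

\subsection{Outline}

In \S\ref{PRELIM SEC} we collect what we need on the Adams filtration (\S\ref{ADAMS SEC}), partial norm maps and Dyer--Lashof operations (\S\ref{DL SEC}), and the Singer construction (\S\ref{SINGER SEC}).

In \S\ref{MAIN SEC} we prove the results above, assuming Lemma \ref{KEY LEM}. Theorem \ref{POWER THM} is proved in \S\ref{POWER SEC}, Theorem \ref{MAIN THM} and Corollary \ref{MAH COR} in \S\ref{RING SEC}, and Theorem \ref{FILT THM} in \S\ref{CONV SEC}.

The proof of Lemma \ref{KEY LEM}, which is purely algebraic, occupies \S\ref{KEY SEC}. Finally, \S\ref{EQUIV SEC} records the consequences for algebras over equivariant operads.

\section{Extended powers and their cohomology}\label{PRELIM SEC}

The material in this section is classical, but we need it in a specific form. We write $H=H\F$, let $A$ be the Steenrod algebra, and put $d=\dim\lambda$. Thus $d=1$ for $p=2$ and $d=2$ for odd $p$.

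\subsection{The Adams filtration}\label{ADAMS SEC}

Fix a minimal Adams resolution $\Sph=\Sph_0\leftarrow\Sph_1\leftarrow\cdots$ and write $K_s=\Sph_s/\Sph_{s+1}$. Each $\Sph_s$ is connective, and each $K_s$ is a finite type product of suspensions of $H$. A map $Z\to\Sph$ has \emph{filtration at least $s$} if it lifts to $\Sph_s$. Precomposing such a map with one which is zero in homology gives a map of filtration at least $s+1$.

We grade $A$-modules cohomologically and abbreviate $\Ext^{s,\delta}(M)=\Ext_A^{s,\delta}(\F,M)$, where $\delta$ is the amount by which maps lower degrees. For any $Z$, mapping into the resolution gives a spectral sequence with
\[
E_1^{s,\delta}=[\Sigma^{\delta-s}Z,K_s],\qquad E_2^{s,\delta}=\Ext^{s,\delta}(H^*Z),\qquad \partial_r\colon E_r^{s,\delta}\to E_r^{s+r,\delta+r-1}.
\]
A map of filtration at least $s$ has filtration exactly $s$ iff its class in $E_r^{s,s}$ is non-zero for large $r$. This requires no convergence hypothesis.

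\subsection{Partial norm maps and Dyer--Lashof operations}\label{DL SEC}

The equivalence \eqref{NORM EQ} sends a unit vector to the configuration formed by its orbit. The resulting map \eqref{PARTIAL EQ} is defined for non-unital $E_N$-rings with $N\geq dn$, is natural in them, and is compatible with increasing $n$.

\begin{notation}
For $X$ finite and $e\geq0$ we write $Z_e=(S^{e\lambda}\otimes X^{\otimes p})_{hC_p}$. The inclusion $S^0\to S^\lambda$ gives maps $Z_e\to Z_{e+1}$, and there are cofiber sequences
\begin{equation}\label{COF EQ}
D_nX\to Z_0\to Z_n .
\end{equation}
The spectrum $D_nX$ is again finite. For $\alpha\colon X\to\Sph$, the map $P_n(\alpha)$ is the restriction of the \emph{total power} $P(\alpha)\colon Z_0\to\Sph_{hC_p}\to\Sph$.
\end{notation}

Let $N\geq3$. By the \emph{Dyer--Lashof operations} on a homology class $v$ of a possibly non-unital $E_N$-ring we mean the operations
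\[
\beta^\varepsilon Q^s,\qquad ds-|v|\leq N-2,
\]
where $\varepsilon\in\{0,1\}$ for odd $p$ and $\varepsilon=0$ for $p=2$. They raise degrees by $ds(p-1)-\varepsilon$. The top operations and the Browder bracket are excluded.

The following is due to Cohen \cite[Ch.~III]{CLM76}; for spectra see \cite[Ch.~III]{BMMS86}, \cite[\S5]{Law20} and \cite[\S16]{GKRW18}. In it, $\Omega R$ is the loop object in non-unital $E_N$-rings, and $e_i$ is the standard $i$-cell of $EC_p=S(\infty\lambda)$.

\begin{theorem}\label{DL THM}
The Dyer--Lashof operations are linear and natural, and satisfy the following.
\begin{enumerate}
\item\label{INST LBL} $Q^sv=0$ if $ds<|v|$, and $Q^sv=v^p$ if $ds=|v|$.
\item\label{CELL LBL} If $d(n+1)\leq N$ and $i<dn$, then $\mu_*(e_i\otimes v^{\otimes p})$ is zero or a scalar multiple of a Dyer--Lashof operation on $v$.
\item\label{ADEM LBL} By the Adem relations, a composite of $m$ operations is a linear combination of composites $\beta^{\varepsilon_1}Q^{s_1}\cdots\beta^{\varepsilon_m}Q^{s_m}$ with $s_j\leq ps_{j+1}-\varepsilon_{j+1}$ for all $j<m$.
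\item\label{LOOP LBL} All products in $H_*\Omega R$ vanish, and the operations commute with the isomorphism $H_*\Omega R\cong H_{*+1}R$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{LB DEF}
A possibly non-unital $E_N$-ring is \emph{locally bounded} if, for each homology class $v$, there is an upper bound on the degrees of the non-zero classes obtained from $v$ by iterating Dyer--Lashof operations.
\end{definition}

\subsection{The Singer construction}\label{SINGER SEC}

By a \emph{comodule} we mean an $A$-module $M$ which is bounded above and finite dimensional in each degree, equipped with Milnor's coaction $\psi\colon M\to M\otimes A_*$ \cite{Mil58}. Examples are the cohomology of a finite spectrum and $A_*$ itself, placed in non-positive degrees.

Write $B=H^*BC_p=\F[t]\otimes\Lambda(\epsilon)$, with $|t|=d$ and $\beta\epsilon=t$, and let $x,y$ denote the classes $t,\epsilon$ in a second copy of $B$. When $p=2$ one has $B=\F[t]$, and everything involving $\epsilon$, $y$ or the $\tau_i$ is to be omitted. The completed coaction on $B$ is
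\[
\psi x=\xi(x)=\sum_{i\geq0}x^{p^i}\xi_i,\qquad
\psi y=y+\tau(x)=y+\sum_{i\geq0}x^{p^i}\tau_i .
\]
A map of graded commutative algebras $A_*\to\mathcal K$ gives a natural \emph{multiplicative operation} on $M\otimes\mathcal K$. These operations form a group, and each is determined by its values on $x$ and $y$.

\begin{definition}[{cf. \cite{Sin81,AGM85}}]
Let $\sigma$ be the multiplicative operation over $B[t^{-1}]$ with $\sigma x=x-t^{1-p}x^p$ and $\sigma y=y-x\epsilon/t$. For $m$ in a comodule $M$ set
\[
\St(m)=t^{(p-1)|m|/d}\,\sigma(m)\in M\otimes B[t^{-1}],
\]
an element of degree $p|m|$. We write $L(M)$ for the $B$-span of these elements. Since $\sigma$ is invertible, $\St$ induces an isomorphism of $B$-modules $M\otimes B\to L(M)$.
\end{definition}

Put $h_t(x)=\St(x)=t^{p-1}x-x^p$, and $\omega=\xi(t)/t$. Over a $t$-adically complete ring, an additive power series $\varphi$ can be written uniquely as
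\begin{equation}\label{DIV EQ}
\varphi(x)=\varphi_{-1}x+\sum_{i\geq0}\varphi_i\,h_t(x)^{p^i},
\end{equation}
since $h_t(x)\equiv-x^p$ modulo $t$. Note that $\varphi(t)=\varphi_{-1}t$. The right hand sides below are additive in $x$, vanish at $x=t$, and have coefficients in the $t$-adic completion $B\widehat\otimes A_*$. They therefore define an algebra map $q\colon A_*\to B\widehat\otimes A_*$, which multiplies degrees by $p$, by the formulas
\begin{align}
\sum_i q(\xi_i)\,h_t(x)^{p^i}&=\omega^{1-p}\,h_{\xi(t)}(\xi(x)),\label{QXI EQ}\\
\sum_i q(\tau_i)\,h_t(x)^{p^i}&=t^{(p-1)/2}\left(\tau(x)+\frac{x\epsilon}{t}-\frac{\xi(x)\,(\epsilon+\tau(t))}{\xi(t)}\right).\label{QTAU EQ}
\end{align}
The next lemma is a form of the Nishida relations.

\begin{lemma}\label{NISH LEM}
If $\psi m=\sum m'\otimes m''$, then
\[
\psi\St(m)=\omega^{(p-1)|m|/d}\sum\St(m')\,q(m'').
\]
In particular, $t^eL(M)$ is an $A$-submodule of $M\otimes B[t^{-1}]$ for all $e\in\Z$.
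\end{lemma}

\begin{proof}
Divide both sides by $\xi(t)^{(p-1)|m|/d}$ and work over $(B\widehat\otimes A_*)[t^{-1}]$. The left side becomes the composite of two multiplicative operations, namely $\psi$ and the operation $\sigma$ with $t,\epsilon$ replaced by $\xi(t),\epsilon+\tau(t)$. The right side becomes the composite of $\sigma$ and the operation given by $m''\mapsto t^{-(p-1)|m''|/d}q(m'')$. It thus suffices to compare the two sides on $x$ and $y$, where they agree by \eqref{QXI EQ} and \eqref{QTAU EQ}.
\end{proof}

\begin{notation}
We write $L_eM=\lim_j t^eL(M)/t^{e+j}L(M)$, the limit being taken degreewise. This is an exact functor of $M$, with natural inclusions $L_{e+1}M\subseteq L_eM$. The terms of the limit are comodules, so $\Ext(L_eM)$ is computed by the limit of their cobar complexes. If $M$ is finite then $L_eM=t^eL(M)$.
\end{notation}

Now let $X$ be finite, and choose an even $r\geq0$ such that $\Sigma^rX$ is the suspension spectrum of a pointed space. Write $\bar\rho$ for the reduced regular representation of $C_p$ and $W=(S^{-r\bar\rho})_{hC_p}$, so that $H^*W=t^{-r(p-1)/d}B$. The diagonal of the space gives a $C_p$-map
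\[
\Delta\colon S^{-r\bar\rho}\otimes X\to X^{\otimes p}.
\]

\begin{lemma}\label{COH LEM}
The map $\Delta$ induces $A$-linear surjections $H^*Z_e\to L_e(H^*X)$, compatibly in $e$. For $e\geq1$ the restriction $H^*Z_e\to H^*Z_{e-1}$ factors through this surjection.
\end{lemma}

\begin{proof}
By Steenrod's calculation \cite[Ch.~VII]{SE62}, $H^*Z_0$ is the sum of a subspace consisting of transfers and the free $B$-module on the external $p$-th powers of a basis of $H^*X$. Further, $\Delta^*$ kills transfers and sends the external power of $m$ to a unit multiple of $\St(m)$. The Thom isomorphisms identify $H^*Z_e$ with $H^*Z_0$, and the restriction with multiplication by $t$. As $t$ kills transfers, both claims follow.
\end{proof}

Lastly, the theorem of Lin--Davis--Mahowald--Adams and Gunawardena states that the residue map $\Sigma B[t^{-1}]\to\F$ induces an isomorphism on $\Ext_A(-,\F)$. The residue pairing identifies the dual of $\Sigma B[t^{-1}]$ with $B[t^{-1}]$, and the dual of the residue with the unit. Dualizing and applying the five lemma gives the following.

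\begin{theorem}[\cite{LDMA80,AGM85}]\label{LIN THM}
For a finite $A$-module $M$, the unit induces isomorphisms $\Ext^{s,\delta}(M)\cong\Ext^{s,\delta}(B[t^{-1}]\otimes M)$.
\end{theorem}

\section{Commutativity and the Adams filtration}\label{MAIN SEC}

In this section we deduce the results of the introduction from the following lemma, which is proved in \S\ref{KEY SEC}. For fixed $f\geq0$ write
\[
\phi(e)=pe+2p^2f+1,
\]
and let $\phi^j$ denote the $j$-th iterate of $\phi$.

\begin{lemma}\label{KEY LEM}
Let $0\leq s,\delta\leq f$ and $e\geq0$. For every comodule $M$, the map
\[
\Ext^{s,\delta}\left(L_{\phi^{s+1}(e)}M\right)\to\Ext^{s,\delta}(L_eM)
\]
is zero.
\end{lemma}

\subsection{Partial norms detect Adams filtration}\label{POWER SEC}

We compare $P_n(\alpha)$ with the total power $P(\alpha)$, and then $P(\alpha)$ with $\alpha$.

\begin{proposition}\label{CONT PROP}
Let $X$ be finite, $\alpha\colon X\to\Sph$ and $n\geq n(f)$. If $P_n(\alpha)$ has filtration greater than $f$, then so does $P(\alpha)$.
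\end{proposition}

\begin{proof}
Set $e_{f+1}=0$ and $e_s=\phi^{s+1}(e_{s+1}+1)+1$ for $0\leq s\leq f$. For $c_0=4pf+3$ one has $\phi(e)+c_0+2\leq p(e+c_0)$. Hence $e_s+1+c_0\leq p^{s+1}(e_{s+1}+1+c_0)$, and so $e_0\leq n(f)$.

By Lemma \ref{COH LEM}, the restriction along $Z_{e_{s+1}}\to Z_{e_s-1}$ factors as
\[
H^*Z_{e_s-1}\to L_{e_s-1}(H^*X)\to L_{e_{s+1}+1}(H^*X)\to H^*Z_{e_{s+1}} .
\]
By Lemma \ref{KEY LEM} it is therefore zero on $\Ext^{s,s}$.

We must show that the composite $\bar P\colon Z_0\to\Sph\to\Sph/\Sph_{f+1}$ is null. To do so we build maps
\[
\gamma_s\colon Z_{e_s}\to\Sph_s/\Sph_{f+1},\qquad 0\leq s\leq f+1,
\]
whose restrictions to $Z_0$ lift $\bar P$. This suffices, as the target of $\gamma_{f+1}$ is zero. The map $\gamma_0$ exists by the hypothesis and \eqref{COF EQ}.

Given $\gamma_s$ with $s\leq f$, let $b\in[Z_{e_s},K_s]$ be its image. We claim that $\partial_1b$ vanishes on $Z_{e_s-1}$. For $s<f$ this holds since $b$ lifts to $\Sph_s/\Sph_{s+2}$. For $s=f$, the restriction of $\partial_1b$ to $Z_0$ is the null composite
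\[
Z_0\to\Sph\to\Sph/\Sph_{f+1}\to\Sigma\Sph_{f+1}\to\Sigma K_{f+1}.
\]
Now $\partial_1b$ is a family of cohomology classes and $L_{e_f}(H^*X)\to L_0(H^*X)$ is injective. These classes thus vanish in $L_{e_f}(H^*X)$, and the claim follows from Lemma \ref{COH LEM}.

It follows that on $Z_{e_{s+1}}$ one has $b=\partial_1a$ for a map $a$ to $\Sigma^{-1}K_{s-1}$, where $K_{-1}=0$. Restrict $\gamma_s$ to $Z_{e_{s+1}}$ and subtract the image of $a$ under $\Sigma^{-1}K_{s-1}\to\Sph_s/\Sph_{f+1}$. This does not change the composite to $\Sph/\Sph_{f+1}$. The result vanishes in $K_s$, and so lifts to the required $\gamma_{s+1}$.
\end{proof}

\begin{proposition}[{cf. \cite{LR12}}]\label{LIN PROP}
Let $X$ be finite. If $\alpha\colon X\to\Sph$ has filtration at most $f$, then so does $P(\alpha)$.
\end{proposition}

\begin{proof}
Choose $r$ in \S\ref{SINGER SEC} so large that $\Sigma^r\alpha$ comes from a map of spaces, and that the module $(B[t^{-1}]/H^*W)\otimes H^*X$ lies in degrees less than $-f$. Let $\pi\colon W\to\Sph_{hC_p}\to\Sph$ be the canonical map. By naturality of the diagonal,
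\[
P(\alpha)\circ\Delta_{hC_p}=\alpha\circ(\pi\otimes X)\colon W\otimes X\to\Sph ,
\]
so it suffices to show that this map has filtration at most $f$.

By Theorem \ref{LIN THM} and the choice of $r$, the map $\pi\otimes X$ induces an isomorphism on $E_2^{s,\delta}$ for $\delta\leq f$. Since $\partial_j$ raises $\delta$ by $j-1$, induction on $j$ shows that the map on $E_j^{s,\delta}$ is injective for $\delta\leq f$ and surjective for $\delta\leq f-j+2$. If $\alpha$ has filtration exactly $s\leq f$, its class in $E_j^{s,s}$ thus has non-zero image for all $j\geq2$. Hence $\alpha\circ(\pi\otimes X)$ also has filtration exactly $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{POWER THM}]
Combine Propositions \ref{CONT PROP} and \ref{LIN PROP}.
\end{proof}

\subsection{Iterated norms and the proof of the main theorem}\label{RING SEC}

Let $I$ be a non-unital $E_N$-ring, with $N\geq3$ and $d(n+1)\leq N$. Given $h\colon X\to I$ with $X$ finite, define finite spectra $X_m$ and maps $h_m\colon X_m\to I$ by
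\[
X_0=X,\quad h_0=h,\qquad X_{m+1}=D_nX_m,\quad h_{m+1}=\mu\circ D_n(h_m).
\]

\begin{lemma}\label{NILP LEM}
Suppose that $I$ is locally bounded and that all products in $H_*I$ vanish. Then, for large $m$, the map $h_m$ is zero on homology in all degrees $\geq0$.
\end{lemma}

\begin{proof}
As a $C_p$-module, $(H_*X_m)^{\otimes p}$ is the sum of a free module and the trivial module spanned by the $p$-th powers of a basis. The free part contributes copies of $H_*S(n\lambda)$ to $H_*D_nX_m$, and the inclusion $S(n\lambda)\to S((n+1)\lambda)$ is null. Hence the image of $H_*D_nX_m$ in $H_*D_{n+1}X_m$ is spanned by classes $e_0\otimes v_1\otimes\cdots\otimes v_p$ and $e_i\otimes v^{\otimes p}$ with $i<dn$.

The map $h_{m+1}$ factors through $D_{n+1}X_m$, and sends classes of the first kind to products, which vanish. By Theorem \ref{DL THM}\ref{CELL LBL},\ref{ADEM LBL} and induction, the image of $h_m$ in homology lies in the span of the classes
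\[
w=\beta^{\varepsilon_1}Q^{s_1}\cdots\beta^{\varepsilon_m}Q^{s_m}v,\qquad s_j\leq ps_{j+1}-\varepsilon_{j+1},
\]
where $v$ runs over a finite basis of the image of $h$.

Suppose that $w\neq0$ and $|w|\geq0$. If some $s_j\leq0$, then $s_1\leq0$. Writing $w=\beta^{\varepsilon_1}Q^{s_1}v'$, Theorem \ref{DL THM}\ref{INST LBL} gives $|v'|\leq ds_1\leq0$. The condition $|w|\geq0$ then forces $|v'|=s_1=\varepsilon_1=0$, so that $w=(v')^p=0$, a contradiction. Thus all $s_j\geq1$, and so $|w|\geq|v|+m$. By local boundedness this is impossible for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN THM}]
Let $n=n(f)$. Since $d(4pf+4)\leq p^{3+2f}\leq p^{(f+2)(f+3)/2}$, we have $d(n+1)\leq N(f)\leq N$.

Let $\iota\colon I\to\Sph$ be the fiber of the unit of $R$, formed in non-unital $E_N$-rings. As $H_*R\neq0$, the unit is injective in homology, so $\Omega R\to I$ is surjective in homology. By Theorem \ref{DL THM}\ref{LOOP LBL}, $I$ satisfies the hypotheses of Lemma \ref{NILP LEM}.

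The maps killed by $R$ are those which factor through $\iota$. Suppose that one of them, with finite source, has filtration at most $f$. Let $s\leq f$ be the least filtration of any such map, attained by $\alpha=\iota h$ with $h\colon X\to I$. As $\iota$ commutes with partial norm maps, $\iota h_{m+1}=P_n(\iota h_m)$. Since $n\geq n(s)$, Theorem \ref{POWER THM} shows that every $\iota h_m$ has filtration at most $s$.

Now take $m$ as in Lemma \ref{NILP LEM}. Since $I$ is a filtered colimit of finite spectra, $h_m$ factors as $X_m\to Y\to I$, with $Y$ finite and $X_m\to Y$ zero on homology in degrees $\geq0$. By minimality of $s$, the map $Y\to\Sph$ lifts to $\Sph_s$. As $\Sph_s$ is connective, the lift factors through the quotient $Y'$ of $Y$ by its $(-1)$-skeleton. But $X_m\to Y'$ is zero on homology in all degrees, since $Y'$ has no homology in negative degrees. Hence $\iota h_m$ has filtration at least $s+1$, a contradiction.
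\end{proof}

\begin{proof}[Proof of Corollary \ref{MAH COR}]
For (i), the bottom cell generates $\pi_0(\Sph/\alpha)$ and $H_0(\Sph/\alpha)=\F$. The unit of any ring structure is non-zero in homology, and is therefore a unit multiple of the bottom cell. Such a ring kills $\alpha$, and Theorem \ref{MAIN THM} applies.

For (ii), choose an $E_{N(f)}$-ring structure on $R$. The fiber $I$ of its unit is finite, so $I\to\Sph$ lifts to $\Sph_{f+1}$ by Theorem \ref{MAIN THM}. Thus $\Sph\to\Sph/\Sph_{f+1}$ extends along the unit. Consider the set of pairs
\[
(u,r)\in(\pi_0R)/p\times[R,\Sph/\Sph_{f+1}]
\]
for which $ru$ is non-zero in $\pi_0(\Sph/\Sph_1)=\F$. As $f$ varies, these sets form an inverse system of non-empty finite sets. An element of the limit gives maps $\Sph\to R\to\lim_f\Sph/\Sph_{f+1}=\Sph^\wedge_p$ whose composite is a $p$-adic unit.
\end{proof}

\subsection{The Adams tower}\label{CONV SEC}

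\begin{proof}[Proof of Theorem \ref{FILT THM}]
The second inclusion is Theorem \ref{MAIN THM}. For the first, consider the $E_\infty$-rings $R_j=\Tot_j(H^{\otimes\bullet+1})$. They have non-zero homology, as they map to $H$. If $\bar H$ is the fiber of $\Sph\to H$, then the tower of fibers of the units $\Sph\to R_j$ is the canonical Adams resolution $\bar H^{\otimes(j+1)}$ \cite[Prop.~2.14]{MNN17}. In particular, $R_{N-1}$ kills all of $F^N$. It remains to show that $R_{N-1}$ is locally bounded when regarded as an $E_N$-ring.

The map $\bar H^{\otimes N}\to\bar H^{\otimes(N-1)}$ is zero in homology. Hence $H_*R_{N-1}$ is spanned by $1$ and the image of $H_*J$, where $J$ is the fiber of $R_{N-1}\to R_{N-2}$. Computing the tower of totalizations in non-unital $E_\infty$-rings shows that $J$ is an $(N-1)$-fold loop object there. By Theorem \ref{DL THM}\ref{INST LBL},\ref{LOOP LBL} we get $Q^sv=0$ for $v\in H_*J$ whenever $ds<|v|+N-1$. This covers all the Dyer--Lashof operations of an $E_N$-ring. As the span of $1$ is closed under the operations, the result follows.
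\end{proof}

\section{Uniform vanishing for the Singer construction}\label{KEY SEC}

This section proves Lemma \ref{KEY LEM}. Most of the work concerns the injective comodules $\Sigma^bA_*$, for $b\in\Z$. Until the final proof we fix $b$, write $1_b$ for the top class of $\Sigma^bA_*$, and abbreviate $L_e=L_e(\Sigma^bA_*)$. All bounds will be independent of $b$.

\subsection{Removing the exterior part}

Let $P_*=\F[\xi_1,\xi_2,\dots]\subseteq A_*$, and let $P$ be its dual. For odd $p$ one has $P=A/\!/E$, with $E$ the exterior algebra on the Milnor primitives. We write $L'_e\subseteq L_e$ for the closure of the $\F[t]$-span of $t^e\St(\Sigma^bP_*)$. By Lemma \ref{NISH LEM} this is a submodule on which $A$ acts through $P$. For $p=2$ we have $P=A$ and $L'_e=L_e$.

\begin{lemma}\label{EXT LEM}
Let $p$ be odd and $a=(p-1)/2$. The image of $\Ext^{s,\delta}(L_{e+sa})\to\Ext^{s,\delta}(L_e)$ is contained in the image of $\Ext_P^{s,\delta}(\F,L'_e)$.
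\end{lemma}

\begin{proof}
Restricting to $E$ amounts to setting $\xi(x)=x$. Expand $\tau(x)$ as in \eqref{DIV EQ}, with coefficients $\tau'_i$ for $i\geq-1$. Modulo any power of $t$, these are obtained from the $\tau_i$ by an invertible $\F[t]$-linear change of variables. Formulas \eqref{QXI EQ} and \eqref{QTAU EQ} become $q(\xi_i)=0$ for $i\geq1$ and $q(\tau_i)=t^a\tau'_i$.

Write $A_*=P_*\otimes\Lambda(\bar\tau_0,\bar\tau_1,\dots)$, with $\bar\tau_i$ the conjugate of $\tau_i$. Over $E$ one has $\psi\bar\tau_i=\bar\tau_i\otimes1-1\otimes\tau_i$. By Lemma \ref{NISH LEM}, the elements $t$ and $\St(\Sigma^bP_*)$ are invariant under $E$, while
\[
\psi\epsilon=\epsilon+t\tau'_{-1},\qquad\psi\St(\bar\tau_i)=\St(\bar\tau_i)-t^a\tau'_i .
\]
Hence the Koszul complex computing $\Ext_E(\F,L_e)$ is the $t$-adic completion of
\[
t^e\F[t]\otimes\St(\Sigma^bP_*)\otimes\Lambda(\epsilon,\St\bar\tau_0,\St\bar\tau_1,\dots)\otimes\F[w_{-1},w_0,w_1,\dots],
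\]
where the $w_i$ have cohomological degree one, $\partial\epsilon=tw_{-1}$ and $\partial\St\bar\tau_i=-t^aw_i$.

Each pair formed by an exterior and a polynomial generator contributes a tensor factor. This factor is the sum of $\F[t]$ in degree zero and two term complexes whose differential is $\pm t$ or $\pm t^a$. The whole complex is therefore the sum of $L'_e$, in degree zero, and a $t$-torsion free complex on which $t^a$ is null-homotopic. It follows that $\Ext^0_E(\F,L_e)=L'_e$, and that $L_{e+a}\to L_e$ is zero on $\Ext^r_E(\F,-)$ for $r>0$.

Thus, in the Cartan--Eilenberg spectral sequence
\[
\Ext_P^{s-r}\left(\F,\Ext_E^r(\F,L_e)\right)\Rightarrow\Ext^s(L_e),
\]
each of the $s$ inclusions $L_{e+sa}\subseteq\dots\subseteq L_{e+a}\subseteq L_e$ is zero on the rows $r>0$. Their composite sends $\Ext^s$ into the image of the edge map from the row $r=0$.
\end{proof}

\subsection{The formal multiplicative group}

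For an integer $a=\sum a_ip^i\geq0$ written in base $p$, define its \emph{weight} to be
\[
w(a)=\sum_i a_i(p^{i+1}-1).
\]

\begin{notation}\label{COMPLEX NOT}
Regard $\F[[z]]$ as a complete coalgebra in which $1+z$ is grouplike. For $c\in\Z_p$, let $\mathcal C(c)$ be its unnormalized cobar complex with coefficients in the character $(1+z)^c$. Thus $\mathcal C(c)^r$ has topological basis $z^{a_1}\otimes\cdots\otimes z^{a_r}$.

Suppose that $(p-1)c\in\Z$, and let $\kappa\geq0$ be an integer. We define the \emph{height} of this basis element to be
\[
p(p-1)c+\kappa+\sum_jw(a_j),
\]
and write $\mathcal C_e(c,\kappa)\subseteq\mathcal C(c)$ for the closed span of the basis elements of height at least $e$.
\end{notation}

We will use the following change of rings theorem \cite[Thm.~3.3]{HS99}, \cite{Hov02}. Let $(C,\Sigma)$ be a flat Hopf algebroid. Let $C\to C'$ be a ring map for which the right unit $C\to C'\otimes_C\Sigma$ is faithfully flat, and put $\Sigma'=C'\otimes_C\Sigma\otimes_CC'$. Then, for any $\Sigma$-comodule $U$, the natural map $\Ext_\Sigma(C,U)\to\Ext_{\Sigma'}(C',C'\otimes_CU)$ is an isomorphism.

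\begin{lemma}\label{COR LEM}
Let $\delta\geq0$ and $\kappa=(p-1)\delta/d$. Either $\Ext_P^{*,\delta}(\F,L'_e)=0$ for all $e$, or there is a $c\in\frac1{p-1}\Z\subseteq\Z_p$ and isomorphisms
\[
\Ext_P^{s,\delta}(\F,L'_e)\cong H^s\,\mathcal C_e(c,\kappa)
\]
which are compatible with the inclusions as $e$ varies.
\end{lemma}

\begin{proof}
Fix $j\geq1$. The ring $C=\F[t]/t^j\otimes\St(P_*)$ is a $P_*$-comodule algebra, and so gives a Hopf algebroid $(C,\Sigma)$ with $\Sigma=C\otimes P_*$. The quotient $U=L'_e/L'_{e+j}$ is a $\Sigma$-comodule, and is free over $C$ on $t^e\St(1_b)$. Its cobar complexes over $P_*$ and over $\Sigma$ coincide.

Let $C\to C'=\F[t]/t^j$ kill the $\St(\xi_i)$ for $i\geq1$. By Lemma \ref{NISH LEM}, the right unit $C\to C'\otimes P_*$ sends $t$ to $\omega t$, and $\St(\xi_i)$ to a power of $\omega$ times $q(\xi_i)$. Modulo $t$ we have $\omega\equiv1$ and, by \eqref{QXI EQ}, $q(\xi_i)\equiv\xi_i^p$. Filtering by powers of $t$ now shows that $C'\otimes P_*$ is free over $C$ on the monomials
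\[
\xi^{(a)}=\prod_i\xi_{i+1}^{a_i},\qquad a=\sum_ia_ip^i,\quad0\leq a_i<p .
\]
So the change of rings theorem applies, and $\Sigma'=(C'\otimes P_*)/(q(\xi_1),q(\xi_2),\dots)$ is free on the $\xi^{(a)}$ over $C'$, via either unit.

The cobar complexes involved are finite dimensional in each bidegree, and the comparison maps are natural in $j$ and $e$. We may therefore pass to the limit over $j$, after which everything is $t$-torsion free. Put $\ell=-(\delta+pb)/d$, and note that $\xi^{(a)}$ has degree $-d\,w(a)$. We conclude that $\Ext^{*,\delta}_P(\F,L'_e)$ vanishes if $\ell\notin\Z$. Otherwise it is computed by a complex with topological basis
\begin{equation}\label{BASIS EQ}
t^{\,\ell+\sum w(a_u)}\St(1_b)\otimes\xi^{(a_1)}\otimes\cdots\otimes\xi^{(a_r)},\qquad\ell+\sum_uw(a_u)\geq e .
\end{equation}

By \eqref{QXI EQ}, the relation $h_{\xi(t)}(\xi(x))=\omega^{p-1}h_t(x)$ holds in $\Sigma'$. Set $z=\omega^{p-1}-1$. Comparing coefficients gives
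\[
z=-\xi(t)^{p-1}\xi_1,\qquad\xi_i^p=\xi(t)^{p-1}\xi_{i+1}\quad(i\geq1).
\]
By induction $z^{p^i}=-\xi(t)^{p^{i+1}-1}\xi_{i+1}$, and hence $z^a=\pm(\omega t)^{w(a)}\xi^{(a)}$. Moving $t$ across a tensor sign changes it by a factor congruent to $1$ modulo $t$. Thus the cochain
\[
t^\ell\St(1_b)\otimes z^{a_1}\otimes\cdots\otimes z^{a_r}
\]
agrees with \eqref{BASIS EQ} up to sign and terms with higher powers of $t$. These cochains therefore form another topological basis.

Since $\omega$ is the ratio of the two units of $\Sigma'$ applied to $t$, it is grouplike, and so is $1+z$. Also $\omega=(1+z)^{1/(p-1)}$, as $\omega\equiv1$ modulo $t$. By Lemma \ref{NISH LEM}, the coaction on $t^\ell\St(1_b)$ is multiplication by $(1+z)^c$, where $(p-1)c=\ell+(p-1)b/d$. The definition of $\ell$ then gives $\ell=p(p-1)c+\kappa$. Our complex is thus $\mathcal C_e(c,\kappa)$.
\end{proof}

\subsection{Long differentials and the proof of the key lemma}

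\begin{lemma}\label{BAR LEM}
Let $c,\kappa$ be as in Notation \ref{COMPLEX NOT}, and let $e,s\geq0$. If $e'>pe+p^2s/2+\kappa$, then the map $H^s\mathcal C_{e'}(c,\kappa)\to H^s\mathcal C_e(c,\kappa)$ is zero.
\end{lemma}

\begin{proof}
We first replace $\mathcal C(c)$ by a smaller complex. Pairing with the powers of $1+z$ identifies the continuous dual of $\F[[z]]$ with the algebra $\mathcal D$ of locally constant functions $\Z_p\to\F$. The basis dual to the $z^a$ consists of the binomial coefficients $\binom{-}{a}$. Writing $\theta_i\in\mathcal D$ for the $i$-th digit, Lucas's theorem says that $\binom{-}{a}=\prod_i\binom{\theta_i}{a_i}$. Hence
\[
\mathcal D=\bigotimes_{i\geq0}\mathcal D_i,\qquad\mathcal D_i=\F[\theta_i]/(\theta_i^p-\theta_i),
\]
and the increasing filtration by weight is the multiplicative one in which $\theta_i$ has weight $p^{i+1}-1$.

Let $\F_c$ be the $\mathcal D$-module given by evaluation at $c$. Then $\mathcal C(c)$ is the dual of the complex obtained by applying $\F_c\otimes_{\mathcal D}-$ to the bar resolution of $\F_0$. A second free resolution of $\F_0$ is the tensor product of the periodic resolutions
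\[
\cdots\longrightarrow\mathcal D_i\xrightarrow{\ \theta_i\ }\mathcal D_i\xrightarrow{\theta_i^{p-1}-1}\mathcal D_i\xrightarrow{\ \theta_i\ }\mathcal D_i .
\]
Here we give the generator in degree $2j+\varepsilon$, for $\varepsilon\in\{0,1\}$, the weight $(pj+\varepsilon)(p^{i+1}-1)$. Both resolutions are filtered free, with exhaustive filtrations which are bounded below, and both remain exact on passing to associated graded objects. They are thus filtered homotopy equivalent.

We may therefore replace $\mathcal C(c)$, with all its subcomplexes $\mathcal C_e(c,\kappa)$, by the completed tensor product of the following complexes. The $i$-th factor has basis elements $u_{i,m}$ for $m=pj+\varepsilon$, of degree $2j+\varepsilon$. Writing $c_i$ for the $i$-th digit of $c$, its non-zero differentials are
\begin{equation}\label{DIFF EQ}
\partial u_{i,pj}=c_i\,u_{i,pj+1}\quad\text{if }c_i\neq0,\qquad\qquad
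\partial u_{i,pj+1}=-u_{i,pj+p}\quad\text{if }c_i=0 .
\end{equation}
A monomial $u=\prod_iu_{i,m_i}$, with almost all $m_i$ zero, has height
\[
\rho(u)+\kappa-\sum_im_i,\qquad\text{where}\quad\rho(u)=p(p-1)c+\sum_im_ip^{i+1}\in\Z .
\]

Define the \emph{index} of $u$ to be the least $i$ with $c_i\neq0$ or $m_i\neq0$. The only monomial with no index is $1=\prod u_{i,0}$ in the case $c=0$. It is a cocycle of height $\kappa<e'$. Applying \eqref{DIFF EQ} in the $i$-th factor matches the monomials of index $i$ in pairs $(u,u')$, with $u$ the source and $u'$ the target.

In such a pair the height increases by at most $(p-1)(p^{i+1}-1)$. The earlier factors of $u$ are cocycles, and a differential in a later factor increases the height by at least $p^{i+2}-1$, which is more. Thus $\partial u$ is a unit multiple of $u'$ plus terms of greater height. Replacing each $u'$ by $\partial u$ exhibits our filtered complex as a product of two term complexes $u\mapsto\partial u$, together with $\F\cdot1$ if $c=0$. A pair contributes to the map in the statement only if $u$ has degree $s-1$ and height less than $e$, while $u'$ has height at least $e'$. We show that this does not occur.

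If $u$ has index $i$, then
\[
\rho(u)\equiv(m_i-c_i)\,p^{i+1}\pmod{p^{i+2}} .
\]
When $c_i\neq0$ we have $m_i\equiv0$ modulo $p$. So $\rho(u)$ is a non-zero multiple of $p^{i+1}$, and $\rho(u')=\rho(u)+p^{i+1}$. When $c_i=0$ we have $m_i\equiv1$ modulo $p$. So $\rho(u)\equiv p^{i+1}$ modulo $p^{i+2}$, and $\rho(u')=\rho(u)+(p-1)p^{i+1}$. In both cases, either $\rho(u)<0$ and $\rho(u')\leq0$, or $\rho(u)\geq p^{i+1}$ and $\rho(u')\leq p\rho(u)$. That is,
\[
\rho(u')\leq\max\{0,\,p\rho(u)\}.
\]
If $u$ has degree $s-1$ and height less than $e$, then $\sum m_i\leq ps/2$, and so $\rho(u)<e+ps/2$. The height of $u'$ is then at most $\rho(u')+\kappa\leq pe+p^2s/2+\kappa<e'$.
\end{proof}

\begin{remark}
The pattern \eqref{DIFF EQ} is a familiar one. For $p=2$ it appears in the work of Hu--Kriz on Real bordism \cite{HK01}. For odd $p$ it appears in the $v_1$-periodic calculations of Miller \cite{Mil78} and Andrews \cite{And15}. What we need from it is the last inequality, which does not involve $c$.
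\end{remark}

\begin{proof}[Proof of Lemma \ref{KEY LEM}]
For $0\leq s,\delta\leq f$ one has $p^2s/2+(p-1)\delta/d\leq p^2f$ and $s(p-1)/2\leq p^2f$. Lemmas \ref{EXT LEM}, \ref{COR LEM} and \ref{BAR LEM} thus show that
\begin{equation}\label{INJ EQ}
\Ext^{s,\delta}(L_{\phi(e)}J)\to\Ext^{s,\delta}(L_eJ)
\end{equation}
is zero for $J=\Sigma^bA_*$ and all $e\geq0$. The same holds for any comodule $J$ which is a sum of shifts of $A_*$, since $L_e$ takes such a sum to a product.

The coaction embeds an arbitrary comodule $M$ into one of this form, giving an exact sequence $0\to M\to J\to M'\to0$. We argue by induction on $s$, for all $M$ at once. By \eqref{INJ EQ}, a class in $\Ext^{s,\delta}(L_{\phi^{s+1}(e)}M)$ vanishes in $\Ext^{s,\delta}(L_{\phi^s(e)}J)$. Its image in $\Ext^{s,\delta}(L_{\phi^s(e)}M)$ is therefore the boundary of a class in $\Ext^{s-1,\delta}(L_{\phi^s(e)}M')$. For $s=0$ this group is zero. For $s>0$ it maps to zero in $\Ext^{s-1,\delta}(L_eM')$ by induction. In either case the original class vanishes in $\Ext^{s,\delta}(L_eM)$.
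\end{proof}

\section{Equivariant analogues}\label{EQUIV SEC}

We end by returning to equivariant operads. Let $G$ be a finite group, $V$ a finite dimensional orthogonal representation, and $E_V$ the $G$-operad of little disks in $V$. For $K\leq G$ we write $\Phi^K$ for geometric fixed points.

\begin{corollary}
Let $R$ be a finite $p$-local $G$-spectrum, and let $K\leq G$ be such that $\Phi^KR\neq0$.
\begin{enumerate}
\item Suppose that $R$ is an $E_V$-algebra with $\dim V^K\geq N(f)$. If $X$ is a finite $G$-spectrum and $R$ kills $\alpha\colon X\to\Sph_G$, then $\Phi^K\alpha$ has Adams filtration greater than $f$.
\item Suppose that $R$ admits $E_V$-algebra structures with $\dim V^K$ arbitrarily large. Then $\Sph^\wedge_p$ is a summand of $(\Phi^KR)^\wedge_p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Keeping centers and radii defines a map of $K$-operads $E_{V^K}\to E_V$, where $K$ acts trivially on the source. The functor $\Phi^K$ is symmetric monoidal and preserves finite objects. Hence $\Phi^KR$ is a non-zero finite $E_N$-ring for $N=\dim V^K$, and in case (i) it kills $\Phi^K\alpha$. Now apply Theorem \ref{MAIN THM} and Corollary \ref{MAH COR}(ii).
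\end{proof}

In particular, (ii) applies to finite algebras over any $N_\infty$-operad \cite{BH15}, as these are $E_V$-algebras for all trivial $V$.

\end{document}
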